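\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\title{Rank rigidity for limit sets and the ergodic dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathsf G}
\newcommand{\PP}{\mathsf P}
\newcommand{\NN}{\mathsf N}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\II}{\mathcal I}
\newcommand{\Gr}{\mathscr G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\vt}{\vartheta}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rank}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}[subsubsection]{Proposition}
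\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a Zariski-dense subgroup of a higher-rank simple Lie group. We prove that either $\Gamma$ acts minimally on the Furstenberg boundary, or there is a non-empty set $\Theta$ of simple roots such that a generic limit flag is transverse to all other points of the $\Theta$-limit set. No regularity, transversality or finite generation is assumed. In the second case $\Gamma$ is acylindrically hyperbolic provided $\Theta$ meets its opposite, which is automatic when the Weyl group contains $-1$. We then extend the zero-mass half of the ergodic dichotomy beyond Anosov groups. In particular, in rank at least $5$, a group with a Patterson-Sullivan measure that charges the conical points of a regular direction acts minimally on the Furstenberg boundary.
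\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be the identity component of the group of real points of a simple real-algebraic group, with real rank at least two. Fix a Cartan subspace $\fa$ and a closed Weyl chamber $\fa^+$, with simple roots $\Delta$ and opposition involution $\ii$. Each non-empty $\vt\subset\Delta$ determines a flag space $\F_\vt$, which is a quotient $\xi\mapsto\xi_\vt$ of the Furstenberg boundary $\F=\F_\Delta$. Benoist \cite{Be} showed that a Zariski-dense subgroup $\Gamma\subset\G$ has a unique minimal closed set $\Lambda\subset\F$, its \emph{limit set}. We write $\Lambda_\vt$ for the image of $\Lambda$ in $\F_\vt$, and $\Lambda^{(2)}$ for the set of transverse pairs in $\Lambda$.

The dynamics of two kinds of discrete groups is well understood. For lattices one has $\Lambda=\F$. For Anosov groups, and more generally for the transverse groups of Canary-Zhang-Zimmer \cite{CZZ}, one \emph{assumes} that distinct points of some $\Lambda_\vt$ are transverse. This assumption makes rank one methods available. In Sambarino \cite{S} it underlies the skew-product structure of directional flows, and hence their ergodic dichotomy.

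Our main result is that, at generic points, the assumption holds for every Zariski-dense group with $\Lambda\neq\F$. Such a group is discrete, because a Zariski-dense subgroup of $\G$ is either discrete or dense.

\begin{defi}
Let $\g\in\Gamma$ be loxodromic, with attracting and repelling flags $\g^+,\g^-\in\F$. We say that $\g$ has \emph{rank one along $\vt$} if, for both signs, every point of $\Lambda_\vt-\{\g^\pm_\vt\}$ is transverse to $\g^\pm$. Such an element acts on $\Lambda_\vt$ with north-south dynamics.
\end{defi}

\begin{thmA}\label{A}
Let $\Gamma\subset\G$ be Zariski-dense with $\Lambda\neq\F$. There is a unique non-empty $\Theta\subset\Delta$ with the following two properties.
\begin{itemize}
\item[(i)] There is an open dense subset of $\Lambda^{(2)}$ such that every loxodromic $\g\in\Gamma$ with $(\g^-,\g^+)$ in this subset has rank one along $\Theta$.
\item[(ii)] If $\sigma\in\Delta-\Theta$, every loxodromic element of $\Gamma$ fixes at least three points of $\Lambda_\sigma$.
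\end{itemize}
The flags $\xi\in\Lambda$ transverse to all of $\Lambda_\Theta-\{\xi_\Theta\}$ form a dense $G_\delta$ subset of $\Lambda$. If $\ii\Theta=\Theta$, then $\Lambda$ is the full preimage of $\Lambda_\Theta$.
\end{thmA}

The pairs $(\g^-,\g^+)$ are dense in $\Lambda^{(2)}$, so (i) provides many elements. A first consequence is that $\Gamma$ acts minimally on $\F$ as soon as it acts minimally on each $\F_\sigma$, $\sigma\in\Delta$.

The model for Theorem \ref{A} is the rank rigidity theorem of Ballmann \cite{Ba} and Burns-Spatzier \cite{BS}. The related results of Kleiner-Leeb \cite{KL}, Quint \cite{Q2} and Zimmer \cite{Z} require a co-compact action on a convex set, and that of Fr\k{a}czyk-Lee \cite{FL} requires a finite Bowen-Margulis measure. Criteria for $\Lambda=\F$ in $\mathsf{SL}_3(\R)$ are given by Dey-Hurtado \cite{DH}. They also construct infinitely generated discrete groups with $\Lambda=\F$, and ask whether a finitely generated one must be a lattice. Examples where $\Lambda$ is the full preimage of a smaller limit set appear in Dey-Douba-Tsouvalas \cite{DDT}.

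Theorem \ref{A} constrains $\Gamma$ as an abstract group.

\begin{thmA}\label{B}
Let $\Gamma\subset\G$ be Zariski-dense with $\Lambda\neq\F$. If $\Theta\cap\ii\Theta\neq\emptyset$, then $\Gamma$ is acylindrically hyperbolic. In particular, if the restricted root system of $\G$ is not of type $A_n$, $D_{2n+1}$ or $E_6$, then every Zariski-dense subgroup of $\G$ acts minimally on $\F$ or is acylindrically hyperbolic.
\end{thmA}

This covers, for instance, $\mathsf{Sp}_{2n}(\R)$, $\mathsf{SU}(p,q)$, and $\mathsf{SO}_0(p,q)$ with $p\neq q$. In these groups a Zariski-dense subgroup with $\Lambda\neq\F$ is therefore SQ-universal and has infinite-dimensional second bounded cohomology, see Osin \cite{O}. For groups preserving a convex projective domain, Islam \cite{I} obtains acylindrical hyperbolicity under the hypothesis that a rank one element exists.

We turn to the measure theory, with the notation of \cite{S}. Let $\fa_\vt$ be the common kernel of the roots in $\Delta-\vt$. Let $a_\vt:\G\to\fa_\vt$ be the Cartan projection and $\beta_\vt:\G\times\F_\vt\to\fa_\vt$ the Busemann-Iwasawa cocycle. For a subspace $V\subset\fa_\vt$, denote by $\mathbb T_r(V)$ its $r$-neighborhood.

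\begin{defi}
Given $\varphi\in\fa_\vt^*$, a probability $\nu$ on $\F_\vt$ is a \emph{$\varphi$-Patterson-Sullivan measure} if $d\g_*\nu/d\nu=e^{-\varphi(\beta_\vt(\g^{-1},\cdot))}$ for all $\g\in\Gamma$. A point $y\in\F_\vt$ is \emph{$V$-conical} if, for some $r$, infinitely many $\g\in\Gamma$ satisfy
\begin{equation}\label{conical}
a_\vt(\g)\in\mathbb T_r(V)\qquad\text{and}\qquad\|\beta_\vt(\g^{-1},y)+a_\vt(\g)\|\le r.
\end{equation}
\end{defi}

The second condition holds, for a suitable $r$, on shadows of any fixed size. The directional conical points of \cite{BLLO,KOW,S} are thus conical in this sense.

\begin{thmA}\label{C}
Let $\Gamma\subset\G$ be Zariski-dense with $\Lambda\neq\F$. Let $\vt=\ii\vt$, let $\nu$ be a $\varphi$-Patterson-Sullivan measure on $\F_\vt$, and let $V\subset\fa_\vt$ be a subspace. Assume one of the following.
\begin{itemize}
\item[(i)] $\vt\subset\Theta\cup\ii\Theta$, the co-dimension of $V$ is at least $3$, and $\F_\vt$ also carries a $(\varphi\circ\ii)$-Patterson-Sullivan measure.
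\item[(ii)] $\vt=\Delta$, $V$ is a line meeting the interior of $\fa^+$, and either $\rk\G\ge5$, or $\rk\G=4$ and $\Theta\cup\ii\Theta=\Delta$.
\end{itemize}
Then for every $r>0$
$$\sum_{\g\,:\,a_\vt(\g)\in\mathbb T_r(V)}e^{-\varphi(a_\vt(\g))}<\infty,$$
and the set of $V$-conical points has zero $\nu$-mass.
\end{thmA}

For Anosov groups the zero-mass statement is due to Burger-Landesberg-Lee-Oh \cite{BLLO} ($\vt=\Delta$, lines), Sambarino \cite{S} (any $\vt$, lines) and Kim-Oh-Wang \cite{KOW} (subspaces). These authors also obtain full mass in low co-dimension, and \cite{BLLO,KOW} show that the bound $3$ is optimal. For a general Zariski-dense group, \cite{BLLO} proves that ergodicity of a regular directional flow is equivalent to divergence of the above series, but decides which case occurs only for Anosov groups. Patterson-Sullivan measures on $\F$ for groups that are Anosov along only some roots are studied by Kim-Zimmer \cite{KZ}.

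Three cases are left open: Theorem \ref{B} when $\Theta\cap\ii\Theta=\emptyset$, Theorem \ref{C}(ii) in rank $4$ when $\Theta\cup\ii\Theta\neq\Delta$, and Theorem \ref{C} for non-lattices with $\Lambda=\F$.

\subsection{General strategy}
Two transverse flags span an apartment, whose chambers are indexed by the Weyl group $\W$. Let $\X\subset\W$ index the chambers that lie in $\Lambda$ whenever the two flags do. Loxodromic dynamics shows that $\X$ is stable under the Demazure product. Combinatorics then gives an alternative. Either $\X$ lies in the top and bottom cosets of a proper parabolic subgroup of $\W$, which is Theorem \ref{A}, or $\Lambda$ is preserved by invertible \emph{perspectivities} between Schubert cells. For $\mathsf{SL}_3(\R)$ the second case says that $\Lambda$ is stable under joining points and intersecting lines.

Perspectivities are a classical tool for buildings, and they play a similar role in \cite{BS,KL}. Here we do not know that their compositions lie in a Lie group. Instead we extract vector fields from compositions close to the identity, in the spirit of Nakai \cite{N}, and deduce that $\Lambda$ contains whole cells.

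For Theorem \ref{C} the Markov coding and the mixing theorem of \cite{S} are not available. We show that the returns to a small box around a rank one axis are linearly ordered. Functions with zero mean along stable or unstable leaves are then almost orthogonal to their translates, as in Gordin's martingale method. The usual stable-unstable quadrilateral expresses a derivative along $\fa_\vt$ as a sum of such functions. Integrating along the heat flow transverse to $V$ bounds the series.

\subsection{Plan of the paper}
Section \ref{prelim} collects preliminaries. Perspectivities are studied in \S\,\ref{persp}, and Theorem \ref{A} is proved in \S\,\ref{rigidity}. Theorems \ref{B} and \ref{C} are proved, independently of each other, in \S\,\ref{acyl} and \S\,\ref{ergodic}.

\section{Flag spaces and Zariski-dense subgroups}\label{prelim}

\subsection{Relative positions}
Let $\mathsf K$ be the maximal compact subgroup, and let $\PP=\mathsf{MAN}$ and $\PP^-=\mathsf{MAN}^-$ be the opposite minimal parabolic subgroups, associated with our choices. Thus $\F=\G/\PP$. We identify simple roots with their reflections. The length on $\W$ is $|\cdot|$, the Bruhat order is $\le$, and $\supp w\subset\Delta$ is the set of letters of a reduced word for $w$. For $J\subset\Delta$, let $\W_J$ be the subgroup it generates and $w_J$ the longest element of $\W_J$. Put $w_0=w_\Delta$ and $\ii(w)=w_0ww_0$.

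Write $\pos(g\PP,h\PP)=w$ if $g^{-1}h\in\PP w\PP$, and let $C_w(\xi)=\{\zeta:\pos(\xi,\zeta)=w\}$. The closure of this Schubert cell is the union of the $C_{w'}(\xi)$ with $w'\le w$. If $J=\Delta-\vt$, then
\begin{equation}\label{cosets}
\begin{aligned}
\zeta_\vt=\xi_\vt&\iff\pos(\xi,\zeta)\in\W_J,\\
\zeta_\vt\text{ is transverse to }\xi&\iff\pos(\xi,\zeta)\in w_0\W_J.
\end{aligned}
\end{equation}
For a transverse pair $(\xi,\eta)=(g\PP,gw_0\PP)$ put $f_w(\xi,\eta)=gw\PP$. The map $f_w$ is analytic and equivariant. The Bruhat decomposition gives the following.
\begin{itemize}
\item[(B1)] One has $\pos(\xi,\zeta)=w$ and $\pos(\zeta,\eta)=w^{-1}w_0$ if and only if $\xi,\eta$ are transverse and $\zeta=f_w(\xi,\eta)$. Also $f_w(\eta,\xi)=f_{w_0w}(\xi,\eta)$.
\item[(B2)] The map $f_w(\xi,\cdot):C_{w_0}(\xi)\to C_w(\xi)$ is a surjective algebraic submersion.
\item[(B3)] If $\g$ is loxodromic and $\zeta\in C_w(\g^-)$, then $\g^n\zeta\to f_w(\g^-,\g^+)$ as $n\to+\infty$.
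\end{itemize}

\subsection{The Demazure product}
This is the associative product $*$ on $\W$ such that, for $\sigma\in\Delta$, $x*\sigma$ is the longer of $x$ and $x\sigma$, and $\sigma*x$ is the longer of $x$ and $\sigma x$. Define also
$$x\triangleleft y=w_0\big((w_0x)*y\big),\qquad y\triangleright x=w_0\big(y*(w_0x)\big).$$
To compute $x\triangleleft y$, read a reduced word for $y$ and multiply $x$ on the right by each letter that decreases the length. To compute $y\triangleright x$, do the same on the left, reading a reduced word for $\ii(y)$ backwards. These descriptions give:
\begin{itemize}
\item[(D1)] $x*y=xy'$ with $y'\le y$ and $|xy'|=|x|+|y'|$. If $y*x=x$, then every letter of $\supp y$ is a left descent of $x$. The powers $x*\cdots*x$ stabilize at $w_{\supp x}$.
\item[(D2)] $x\triangleleft w_J$ is the shortest element of $x\W_J$, and $w_J\triangleleft x=w_Jx$ for $x\in\W_J$.
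\item[(D3)] $y\triangleright x=y'x$ with $y'\le\ii(y)$ and $|y'x|=|x|-|y'|$. Here $y'\neq e$ if $\supp\ii(y)$ contains a left descent of $x$, and $y'=\ii(y)$ if $|\ii(y)x|=|x|-|y|$.
\end{itemize}
Suppose $\pos(\xi,\zeta)=x$. All points of $C_\sigma(\zeta)$ but at most one are in position $x*\sigma$ from $\xi$. By induction on $|y|$:
\begin{itemize}
\item[(D4)] If $\pos(\xi,\zeta)=x$, then $C_y(\zeta)\cap C_{x*y}(\xi)$ is a dense semi-algebraic subset of $C_y(\zeta)$.
\end{itemize}

\subsection{The limit set is thick}
A Zariski-dense subgroup $\Gamma\subset\G$ is fixed for the rest of the paper. We use the following facts from Benoist \cite[\S\,3.6]{Be}. The set $\Lambda$ is Zariski-dense. Every non-empty closed invariant subset of $\F_\vt$ contains $\Lambda_\vt$. The pairs $(\g^-,\g^+)$, with $\g\in\Gamma$ loxodromic, form a dense subset of $\Lambda\times\Lambda$.

Call a subset $E$ of an analytic manifold \emph{thick} if no non-zero analytic germ, at any point of $E$, vanishes on $E$. Products of thick sets are thick, and so are their images under analytic submersions.

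\begin{lemma}\label{thick}
The set $\Lambda$ is thick. Hence so is every $\Lambda_\vt$.
\end{lemma}

\begin{proof}
Suppose $F\not\equiv0$ is analytic on a connected open set $O$ meeting $\Lambda$, and vanishes on $O\cap\Lambda$. Choose a loxodromic $\g\in\Gamma$ with $\g^+\in O$. In exponential coordinates on $C_{w_0}(\g^-)$ centered at $\g^+$, it acts as a commuting product $ma$ of linear maps. Here $m$ lies in a compact group and $a$ is diagonal with entries in $(0,1)$.

The Taylor monomials of $F$ are eigenvectors for composition with $a$. Let $c$ be the largest eigenvalue that occurs, and $F_0\neq0$ the sum of the finitely many corresponding terms. If $k\to\infty$ with $m^k\to1$, then $c^{-k}F\circ\g^k\to F_0$. So the polynomial $F_0$ vanishes on $\Lambda\cap C_{w_0}(\g^-)$, contradicting Zariski-density.
\end{proof}

\subsection{Persistent positions}
Define
$$\X=\big\{w\in\W:f_w(\xi,\eta)\in\Lambda\text{ for all }(\xi,\eta)\in\Lambda^{(2)}\big\}.$$
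Then $e\in\X$, and $w_0\X=\X$ by (B1). Let $\Omega\subset\Lambda^{(2)}$ be the set of pairs with $f_w(\xi,\eta)\notin\Lambda$ for all $w\notin\X$. It is invariant under exchanging $\xi$ and $\eta$.

\begin{prop}\label{persistent}
\leavevmode
\begin{itemize}
\item[(i)] The set $\Omega$ is open and dense in $\Lambda^{(2)}$.
\item[(ii)] If $\g\in\Gamma$ is loxodromic with $(\g^-,\g^+)\in\Omega$, then $\pos(\g^\pm,\zeta)\in\X$ for all $\zeta\in\Lambda$.
\item[(iii)] The set $\X$ is stable under $*$, $\triangleleft$ and $\triangleright$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $U_1,U_2,V_1,V_2$ be non-empty open subsets of $\Lambda$. Choose a loxodromic $\g$ with $\g^-\in U_2$ and $\g^+\in V_1$. Choose $\xi\in U_1$ transverse to $\g^-$ and $\eta\in V_2$ transverse to $\g^+$. For large $n$, the pair $(\xi,\g^{-n}\eta)$ lies in $U_1\times U_2$ and its image by $\g^n$ lies in $V_1\times V_2$. So every non-empty open invariant subset of $\Lambda^{(2)}$ is dense. This applies to $\{f_w\notin\Lambda\}$ for each $w\notin\X$.

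(ii) If $\pos(\g^-,\zeta)=w$, then $f_w(\g^-,\g^+)\in\Lambda$ by (B3), so $w\in\X$. The same applies to $\g^{-1}$.

(iii) Let $x,y\in\X$, take $\g$ as in (ii), and put $\zeta=f_x(\g^-,\g^+)\in\Lambda$. By (B2) and (D4), for all $\eta$ outside a proper subvariety of $\F$ the flag $f_y(\zeta,\eta)$ is defined and lies in $C_{x*y}(\g^-)$. We may take $\eta\in\Lambda$. Then $f_y(\zeta,\eta)\in\Lambda$, and (ii) gives $x*y\in\X$. The other two operations follow since $w_0\X=\X$.
\end{proof}

\section{Perspectivities}\label{persp}

\subsection{Closed sets with many symmetries}

\begin{lemma}\label{symmetries}
Let $C$ and $T$ be analytic manifolds. Let $E\subset C$ be closed, non-empty and thick, let $S\subset T$ be thick, and let $t_0\in S$. Let $(t,z)\mapsto\Phi_t(z)\in C$ be analytic on a neighborhood of $\{t_0\}\times C$, with $\Phi_{t_0}=\mathrm{id}$. Assume that:
\begin{itemize}
\item[(a)] for $t\in S$, one has $\Phi_t(z)\in E$ if and only if $z\in E$;
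\item[(b)] for no $z\in C$ does the germ of $t\mapsto\Phi_t(z)$ at $t_0$ take values in a submanifold of positive co-dimension.
\end{itemize}
Then $E$ has non-empty interior.
\end{lemma}

\begin{proof}
Let $n=\dim C$. Consider the analytic charts $U\times U'\subset\R^k\times\R^{n-k}$ of $C$ in which $E=U\times E'$ and $(0,0)\in E$. They exist for $k=0$. Choose one with $k$ maximal, and suppose $k<n$. The set $E'$ is thick and closed in $U'$.

Let $\Psi_t(z)$ be the second coordinate of $\Phi_t(0,z)$. For $t\in S$ near $t_0$ this is a diffeomorphism near $0$, and by (a) both $\Psi_t$ and its inverse preserve $E'$. By (b), the germ $F(t,z)=\Psi_t(z)-z$ is not zero.

Expand the components of $F$ in powers of $z$. The coefficients generate an ideal in the Noetherian ring of analytic germs at $t_0$, so finitely many of them, $c_1,\dots,c_m$, generate it. In the ring of germs in $(t,z)$, the components of $F$ lie in $(c_1,\dots,c_m)+(z)^N$ for every $N$. Krull's intersection theorem gives analytic maps $F_i$ with
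$$F(t,z)=\sum_ic_i(t)F_i(t,z).$$
Since $S$ is thick, there are $t_j\to t_0$ in $S$ with $\eps_j=\max_i|c_i(t_j)|>0$. Note that $\eps_j\to0$. Along a subsequence, $F(t_j,\cdot)/\eps_j$ converges with all its derivatives, on a fixed neighborhood of $0$, to an analytic vector field $Y$. Some Taylor coefficient of $Y$ equals $\pm1$, so $Y\not\equiv0$.

We have $\Psi_{t_j}^{\pm1}=\mathrm{id}\pm\eps_jY+o(\eps_j)$ uniformly. By convergence of Euler's scheme, the iterates $\Psi_{t_j}^{\lfloor s/\eps_j\rfloor}$ converge to the time $s$ flow of $Y$, for small $s$ of either sign. This local flow therefore preserves $E'$. By thickness, $Y$ is non-zero at points of $E'$ arbitrarily close to $0$. In an analytic flow box at such a point, $E'$ is a product with an interval. This contradicts the maximality of $k$.
\end{proof}

\subsection{Filling Schubert cells}
For $y\in\W$ put $y^*=\ii(y)^{-1}$. Call $y$ \emph{small} if for every positive root $\alpha$ there is a positive root $\delta$ with
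$$y^{-1}\delta>0\qquad\text{and}\qquad(\alpha,\delta)>0.$$

\begin{prop}\label{fill}
If $y$ is small and $y,y^*\in\X$, then $\overline{C_y(\xi)}\subset\Lambda$ for every $\xi\in\Lambda$.
\end{prop}

\begin{proof}
Consider the maps
$$\pi_\xi=f_y(\xi,\cdot):C_{w_0}(\xi)\to C_y(\xi),\qquad\pi^*_\eta=f_{y^*}(\eta,\cdot):C_{w_0}(\eta)\to C_{y^*}(\eta).$$
If $\zeta\in C_y(\xi)$ is transverse to $\eta$, then $\pos(\zeta,\pi^*_\eta\zeta)=w_0y^*=y^{-1}w_0$. By (B1), $\pi_\eta^*\zeta$ is transverse to $\xi$ and $\pi_\xi\pi^*_\eta\zeta=\zeta$. Exchanging $y$ and $y^*$, we see that $\pi^*_\eta$ and $\pi_\xi$ are inverse bijections between $C_y(\xi)\cap C_{w_0}(\eta)$ and $C_{y^*}(\eta)\cap C_{w_0}(\xi)$. These are the perspectivities. When $\xi,\eta\in\Lambda$, both preserve $\Lambda$.

Fix $\xi\in\Lambda$, and choose $\eta\in\Lambda$ transverse to some point of $\Lambda\cap C_y(\xi)$. Put $C=C_y(\xi)\cap C_{w_0}(\eta)$ and $E=\Lambda\cap C$. Then $E$ is an open subset of $\pi_\xi(\Lambda\cap C_{w_0}(\xi))$, so it is thick by (B2) and Lemma \ref{thick}. For $t=(\xi',\eta')$ near $t_0=(\xi,\eta)$, define
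$$\Phi_t=\pi_\xi\,\pi^*_{\eta'}\,\pi_{\xi'}\,\pi^*_\eta.$$
This family is analytic near $\{t_0\}\times C$, and $\Phi_t=\mathrm{id}$ when $\xi'=\xi$. It satisfies hypothesis (a) of Lemma \ref{symmetries} with $S=\Lambda\times\Lambda$.

We check (b). Fix $\zeta\in C$, and suppose that $\Phi_t(\zeta)$ stays in a submanifold whose tangent space at $\zeta$ is $D\subset T_\zeta C$. This is a statement about $\G$ alone, so we may assume that $(\xi,\zeta,\pi_\eta^*\zeta)=(\PP,y\PP,w_0\PP)$. The space of pairs $(\xi',\zeta')$ in position $y$ is $\G/\mathsf Q$, with $\mathsf Q=\PP\cap y\PP y^{-1}$. It fibers over $\F$, and its fiber over $\xi$ is $C_y(\xi)$. For $\eta'$ near $\eta$, consider the local section and the local retraction onto this fiber
$$\Sigma_{\eta'}(\xi')=\big(\xi',\pi_{\xi'}\pi^*_{\eta'}\zeta\big),\qquad R_{\eta'}(\xi',\zeta')=\pi_\xi\pi^*_{\eta'}\zeta'.$$
Let $H_{\eta'}\subset\fg/\mathfrak q$ be the tangent space of the section at $(\xi,\zeta)$. Since $R_{\eta'}\Sigma_{\eta'}$ is constant, $dR_{\eta'}$ is the projection onto $T_\zeta C$ along $H_{\eta'}$. Differentiating $\Phi_t(\zeta)=R_{\eta'}\Sigma_\eta(\xi')$ at $\xi'=\xi$ gives $H_\eta\subset H_{\eta'}\oplus D$. Comparing dimensions,
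\begin{equation}\label{horizontal}
H_{\eta'}\subset H_\eta\oplus D\qquad\text{for all $\eta'$ near $\eta$.}
\end{equation}

Let $\NN'=\NN\cap y\NN y^{-1}$. By (B1) and (B2), the flags $\pi^*_{\eta'}\zeta=f_{y^{-1}w_0}(\zeta,\eta')$ fill a neighborhood of $w_0\PP$ in $C_{y^{-1}w_0}(\zeta)=\NN'w_0\PP$. The image of $\Sigma_{\eta'}$ is the orbit of $(\xi,\zeta)$ under the stabilizer of $\pi_{\eta'}^*\zeta$. So if $\pi_{\eta'}^*\zeta=nw_0\PP$ with $n\in\NN'$, then $H_{\eta'}$ is the image of $\Ad(n)\mathfrak p^-$. By \eqref{horizontal}, $H_\eta\oplus D$ contains the image of the span $\mathfrak s$ of $\Ad(\NN')\mathfrak p^-$.

The orthogonal of $\mathfrak s$ for the Killing form is an $\mathsf A\NN'$-invariant subspace of $\fn^-$. If it is non-zero, then so is its $\mathsf A$-invariant subspace of $\NN'$-fixed vectors. We then find a positive root $\alpha$ and a non-zero $Y\in\fg_{-\alpha}$ that commutes with every $\fg_\delta$ such that $\delta>0$ and $y^{-1}\delta>0$. But $Y$ belongs to an $\mathfrak{sl}_2$-triple whose semi-simple element is the coroot of $\alpha$. Hence $\operatorname{ad}Y$ is injective on $\fg_\delta$ whenever $(\alpha,\delta)>0$, contradicting smallness. So $\mathfrak s=\fg$ and $D=T_\zeta C$, which proves (b).

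By Lemma \ref{symmetries}, $E$ has an interior point $\zeta$. If $\xi'\in\Lambda$ is near $\xi$ and $\zeta'\in C_y(\xi')$ is near $\zeta$, then $\pi_\xi\pi_\eta^*\zeta'\in E$, and therefore $\zeta'\in\Lambda$. Choose a loxodromic $\g\in\Gamma$ with $(\g^-,\g^+)$ near $(\xi,\pi^*_\eta\zeta)$. Then $\Lambda$ contains a neighborhood of $f_y(\g^-,\g^+)$ in $C_y(\g^-)$, and by (B3) it contains the whole cell. Finally, the set of $\xi'$ with $C_y(\xi')\subset\Lambda$ is closed and invariant, so it contains $\Lambda$.
\end{proof}

We need two families of small elements.

\begin{lemma}\label{small}
The element $y$ is small if either
\begin{itemize}
\item[(i)] $y=w_J$ with $J\neq\Delta$, or
\item[(ii)] $y^*=y$ and $|y^2|=2|y|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The positive roots $\delta$ with $y^{-1}\delta>0$ are those outside the span of $J$. They span $\fa^*$, since the Dynkin diagram is connected. If $\alpha$ is one of them, take $\delta=\alpha$. Otherwise the reflection in $\alpha$ permutes them, and they are not all orthogonal to $\alpha$. So one of them has $(\alpha,\delta)>0$.

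(ii) Since $|y^2|=2|y|$, no positive root is made negative by both $y$ and $y^{-1}$. If $\delta>0$ is fixed by $\ii$, then $y^{-1}\delta=\ii(y\delta)$ has the same sign as $y\delta$, so both are positive. Like every involution of $\W$, the element $w_0$ is a product of reflections in pairwise orthogonal positive roots $\delta_j$. These form a basis of the fixed space of $\ii=-w_0$, which contains the sum $\varrho$ of the positive roots. For every positive root $\alpha$,
$$0<(\varrho,\alpha)=\sum_j\frac{(\varrho,\delta_j)}{(\delta_j,\delta_j)}(\delta_j,\alpha).$$
Hence some $(\delta_j,\alpha)$ is positive.
\end{proof}

\section{Rank rigidity}\label{rigidity}

\subsection{Supports of persistent positions}
Let $\II$ be the family of subsets $J\subset\Delta$ with $w_J\in\X$. It contains $\emptyset$ and $\Delta$.

\begin{lemma}
The family $\II$ contains $\supp x$ for every $x\in\X$, and is stable under unions and intersections.
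\end{lemma}

\begin{proof}
The first assertion follows from (D1). Applied to $w_J*w_K$, it gives unions. By (D2), $w_J\triangleleft w_K=w_Jw_{J\cap K}$ and $w_J\triangleleft(w_Jw_{J\cap K})=w_{J\cap K}$. This gives intersections.
\end{proof}

\begin{lemma}\label{shortest}
Let $J\in\II-\{\Delta\}$, and let $y$ have minimal length in $\X-\W_J$. Then $y$ is the shortest element of $y\W_J$. If $x\in\X$ and $\supp\ii(x)$ contains a left descent of $y$, then $y^{-1}\le\ii(x)$.
\end{lemma}

\begin{proof}
The first assertion holds because $y\triangleleft w_J\in\X-\W_J$. By (D3), $z=x\triangleright y\in\X$ is a proper right factor of a reduced word for $y$. So $z$ is also shortest in its coset $z\W_J$, and $z\in\W_J$ by minimality of $y$. Thus $z=e$. As $z=x'y$ with $x'\le\ii(x)$, the result follows.
\end{proof}

Let $I\in\II$ be the union of all members of $\II$ other than $\Delta$.

\subsection{The alternative}

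\begin{prop}\label{full}
If $I=\Delta$, then $\Lambda=\F$.
\end{prop}

\begin{proof}
For $\sigma\in\Delta$, let $I_\sigma$ be the smallest member of $\II$ containing $\sigma$. By hypothesis $I_\sigma\neq\Delta$. We claim that $I_\sigma\subset\ii I_{\sigma'}$ for some $\sigma'$.

Let $J$ be the largest member of $\II$ not containing $\sigma$, and let $y$ have minimal length in $\X-\W_J$. Its support belongs to $\II$ and is not contained in $J$, so it contains $I_\sigma$. Choose $\sigma'$ so that $\ii\sigma'$ is a left descent of $y$. Lemma \ref{shortest} with $x=w_{I_{\sigma'}}$ gives $\supp y\subset\ii I_{\sigma'}$, proving the claim.

Now let $I_\sigma$ be maximal for inclusion among these sets. Applying the claim twice gives $I_\sigma\subset\ii I_{\sigma'}\subset I_{\sigma''}$, so $\ii I_\sigma=I_{\sigma'}\in\II$. Thus $y=w_{I_\sigma}$ and $y^*=w_{\ii I_\sigma}$ both lie in $\X$. By Lemma \ref{small}(i), Proposition \ref{fill} applies to $y$. The maximal sets $I_\sigma$ cover $\Delta$, so $\Lambda$ contains $C_\sigma(\xi)$ for every $\sigma\in\Delta$ and every $\xi\in\Lambda$. By induction on $|w|$ it contains every $C_w(\xi)$.
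\end{proof}

\begin{prop}\label{twocosets}
If $I\neq\Delta$, then $\X\subset\W_I\cup w_0\W_I$.
\end{prop}

\begin{proof}
By definition of $I$, every element of $\X-\W_I$ has support $\Delta$. Let $y$ be one of minimal length. Lemma \ref{shortest} with $x=y$ gives $y^{-1}\le\ii(y)$. The two lengths agree, so $y^*=y$.

Write $y*y=yy'$ as in (D1). By (D3), $y'=y\triangleright(yy')$ belongs to $\X$. Suppose that $y'\notin\W_I$. Since $y'\le y$, minimality forces $y'=y$, that is, $|y^2|=2|y|$. Lemma \ref{small}(ii) and Proposition \ref{fill} then show that $\X$ contains every $w\le y$, and so every simple reflection. As the rank is at least two, this contradicts $I\neq\Delta$.

Hence $y*y\in y\W_I$, and $z=y*w_I$ satisfies $y*z=z$. Since $\supp y=\Delta$, (D1) gives $z=w_0$. So $y$ is the shortest element of $w_0\W_I$. The shortest element of any other coset of $\W_I$ is strictly shorter than $y$. For $x\in\X-\W_I$, the element $x\triangleleft w_I$ lies in $\X-\W_I$ and so has length at least $|y|$. Therefore $x\in w_0\W_I$.
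\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{full}, the set $\Theta=\Delta-I$ is non-empty. Property (i) holds for the subset $\Omega$, by Propositions \ref{persistent} and \ref{twocosets} together with \eqref{cosets}.

Let $\sigma\in I$, with fundamental weight $\varpi$. Since $w_I\in\X$, every loxodromic $\g\in\Gamma$ fixes the point $f_{w_I}(\g^-,\g^+)_\sigma$ of $\Lambda_\sigma$. This point differs from $\g_\sigma^\pm$. Indeed $\varpi-w_I\varpi$ is non-zero and lies in the span of $I$, whereas the dominant weight $\varpi-w_0\varpi$ involves every simple root. This proves (ii). The two properties determine $\Theta$, since an element of rank one along $\Theta$ fixes only two points of $\Lambda_\sigma$ when $\sigma\in\Theta$.

For each $k$, consider the flags $\xi\in\Lambda$ transverse to all points of $\Lambda_\Theta$ at distance at least $1/k$ from $\xi_\Theta$. They form an open set. The intersection over $k$ is dense by (i).

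Finally, if $\ii I=I$, then Proposition \ref{fill} applies to $y=w_I$. The closure of $C_{w_I}(\xi)$ is the fiber of $\F\to\F_\Theta$ through $\xi$.
\end{proof}

\section{Acylindrical hyperbolicity}\label{acyl}

We prove Theorem \ref{B} by checking the projection axioms of Bestvina-Bromberg-Fujiwara \cite{BBF}. The idea of deducing acylindrical hyperbolicity from north-south dynamics and a weak convergence property is due to Sun \cite{Su}.

\subsection{A convergence property}
Let $\vt=\Theta\cap\ii\Theta$, assumed non-empty, and put $Z=\Lambda_\vt$. Let $\g_0\in\Gamma$ have rank one along $\Theta$, and put $p^\pm=(\g_0^\pm)_\vt$. Call a point of $\Gamma p^+\cup\Gamma p^-$ an \emph{endpoint}. An endpoint is transverse to every other point of $Z$.

Let $\fn$ be the nilradical of the parabolic subalgebra of type $\vt$. The orbit of the line $\bigwedge^{\dim\fn}\fn$ spans an irreducible submodule $\mathsf V$ of $\bigwedge^{\dim\fn}\fg$, and embeds $\F_\vt$ in $\mathbb P(\mathsf V)$. The Killing form induces a non-degenerate invariant form $\langle\,,\rangle$ on $\mathsf V$. Two flags $z,z'$ are transverse exactly when $\langle z,z'\rangle\neq0$.

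Let $g_n$ be distinct elements of $\Gamma$. After extraction, $g_n/\|g_n\|$ converges to a non-zero $T\in\operatorname{End}(\mathsf V)$, and $g_n^{-1}/\|g_n\|$ converges to its adjoint $T^*$. One has $T^*T=0$, so $\im T$ is totally isotropic. Also $\ker T=(\im T^*)^\perp$. On $Z-\ker T$ the maps $g_n$ converge to $T$ locally uniformly. The set $Z-\ker T$ spans $\mathsf V$ by Zariski-density, so $\im T$ is spanned by points of $Z$, and likewise $\im T^*$. We deduce two facts.
\begin{itemize}
\item[(C1)] If $z_n\to z$ and $z_n'\to z'$ in $Z$, and $g_nz_n$ and $g_nz'_n$ have transverse limits, then $z$ or $z'$ lies in $\ker T$.
\item[(C2)] If an endpoint $p$ lies in $\ker T$, then $\im T^*=p$. So $T$ has rank one and $Z\cap\ker T=\{p\}$, and $g_n$ converges to a constant, locally uniformly on $Z-\{p\}$.
\end{itemize}

\begin{lemma}\label{coset}
If $g_n\in\Gamma$ and $g_n\{p^-,p^+\}\to\{p^-,p^+\}$, then a subsequence of $(g_n)$ lies in a single coset $g\langle\g_0\rangle$.
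\end{lemma}

\begin{proof}
Fix $z\in Z-\{p^\pm\}$. The group $\langle\g_0\rangle$ acts co-compactly on $Z-\{p^\pm\}$. Multiplying $g_n$ on the right by a power of $\g_0$, we may assume that $z_n=g_n^{-1}z$ stays in a compact subset of $Z-\{p^\pm\}$. Suppose the $g_n$ are distinct. By (C1) one of $p^\pm$ lies in $\ker T$, say $p^+$. By (C2), $g_np^-$ and $g_nz_n=z$ have the same limit, a contradiction.
\end{proof}

\subsection{Projections between axes}
Fix vectors representing $p^\pm$ and define
$$\tau(z)=\log\frac{|\langle z,p^-\rangle|}{|\langle z,p^+\rangle|}.$$
This is a continuous map $Z\to[-\infty,\infty]$, infinite exactly at $p^\pm$. Let $E\subset\Gamma$ be the stabilizer of $\{p^-,p^+\}$. It acts on $\R$ by isometries so that $\tau$ is equivariant, and $\g_0$ acts as a translation of length $l>0$. By Lemma \ref{coset}, $\langle\g_0\rangle$ has finite index in $E$, so this action is proper.

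The space $\Gamma\times_E\R$ is a disjoint union of lines $Y_g$, indexed by the cosets $gE$. For $gE\neq hE$, define the projection of $Y_h$ to $Y_g$ as the pair of points $[g,\tau(g^{-1}hp^\pm)]$. Let $d_{Y}(Y',Y'')$ be the diameter of the union of the projections of $Y'$ and $Y''$ to $Y$.

\begin{prop}
There is a constant $K$ such that:
\begin{itemize}
\item[(P0)] the projections are well defined and have diameter at most $K$;
\item[(P1)] for distinct $Y,Y',Y''$, at most one of $d_Y(Y',Y'')$ and $d_{Y'}(Y,Y'')$ exceeds $K$;
\item[(P2)] for all $Y',Y''$, only finitely many $Y$ satisfy $d_Y(Y',Y'')>K$.
\end{itemize}
\end{prop}

\begin{proof}
(P0) Otherwise there are $g_n\notin E$ for which $|\tau(g_np^+)-\tau(g_np^-)|$ is infinite or tends to infinity. After multiplying on the left by powers of $\g_0$, we have $g_n\{p^\pm\}\to\{p^\pm\}$. By Lemma \ref{coset} the pair $g_n\{p^\pm\}$ is constant along a subsequence. Then $g_n\in E$, a contradiction. Let $K_0$ be the bound obtained.

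(P1) Suppose that both $d_{Y_e}(Y_{g_n},Y_{h_n})$ and $d_{Y_{g_n}}(Y_e,Y_{h_n})$ tend to infinity. Translate the configuration by a power of $\g_0$, and multiply $g_n$ on the right by another. By (P0) we can arrange in this way that $\tau(g_np^\pm)$ and $\tau(g_n^{-1}p^\pm)$ are bounded. Put $z_n=h_np^+$. After extraction, $z_n\to p$ and $g_n^{-1}z_n\to p'$, with $p,p'\in\{p^\pm\}$.

If $g_n$ is constant, or if the $g_n$ are distinct and $p'\notin\ker T$, then $g_np'\to p$. This is excluded by our normalization. If $p'\in\ker T$, then $\im T^*=p'$ and $\im T$ is a point of $Z$. This point is transverse to some $p''\in\{p^\pm\}$. So $p''\notin\ker T^*$ and $g_n^{-1}p''\to p'$, which is also excluded.

(P2) Choose $t>K_0$ so large that every point of $\{\tau\ge t\}$ is transverse to every point of $\{\tau\le-t\}$. By (P0) we need only consider $Y_h\neq Y_{h'}$. The endpoints $z=hp^+$ and $z'=h'p^+$ are then distinct. Suppose that infinitely many lines $Y_{g_n}$ satisfy $d_{Y_{g_n}}(Y_h,Y_{h'})>2t+l+2K_0$. We can choose the representatives so that $u_n=g_n^{-1}$ sends $z$ into one of the two sets above and $z'$ into the other. Apply (C1) to $(u_n)$: say $z\in\ker T$. By (C2), $u_nhp^-$ and $u_nz'$ have the same limit. So $|\tau(u_nhp^+)-\tau(u_nhp^-)|>K_0$ for large $n$, contradicting (P0).
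\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By \cite[Theorems A and B]{BBF}, the axioms (P0)--(P2) yield a quasi-tree with an isometric $\Gamma$-action. It contains the lines $Y_g$ isometrically and equivariantly, and the nearest-point projection of any one of them to another is uniformly bounded.

The element $\g_0$ translates along $Y_e$. Fix $o\in Y_e$ and $D>0$. If $g$ moves both $o$ and $\g_0^No$ by at most $D$, then the projection of $Y_g$ to $Y_e$ has diameter at least $Nl-4D$. For large $N$ this forces $g\in E$, and by properness only finitely many such $g$ exist. So $\g_0$ is a loxodromic WPD element. A group that has such an element for an action on a hyperbolic space is virtually cyclic or acylindrically hyperbolic \cite[Theorem 1.2]{O}. Zariski-density excludes the first case.

For the last assertion, $\ii$ is trivial unless the type is $A_n$, $D_{2n+1}$ or $E_6$.
\end{proof}

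\section{Directional conical points}\label{ergodic}

We place ourselves in the setting of Theorem \ref{C}, so that $\vt_0=\vt\cap(\Theta\cup\ii\Theta)$ is non-empty. Let $d$ be the co-dimension of $V$. We are in at least one of two situations:
\begin{itemize}
\item[(I)] $\vt_0=\vt$ and $d\ge3$;
\item[(II)] $\vt=\Delta$, $V$ is a line meeting the interior of $\fa^+$, and $d\ge4$.
\end{itemize}
We assume that a $(\varphi\circ\ii)$-Patterson-Sullivan measure $\bar\nu$ is given. In case (ii) of the theorem this assumption is removed at the very end. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The Bowen-Margulis measure}
Conjugating $\Gamma$ changes Cartan projections by a bounded amount, and transports Patterson-Sullivan measures up to a continuous density. To prove convergence of the series we may thus assume that $\Gamma$ contains an element $\g_0$ of rank one along $\Theta$ with $(\g_0^-,\g_0^+)=(w_0\PP,\PP)$. Put $p^\pm=(\g_0^\pm)_\vt$. The stabilizer of $p=(p^-,p^+)$ is a Levi subgroup $\mathsf L$, and $\G/\mathsf L$ is the space $\F_\vt^{(2)}$ of transverse pairs.

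We recall some material from \cite[\S\,4]{S}. For $\sigma\in\Delta$, let $\mathsf V_\sigma$ be an irreducible proximal representation whose highest weight $\chi_\sigma$ is a multiple of the fundamental weight. Let $e_\sigma$ be a highest weight vector and $e_\sigma^*$ the corresponding coordinate. For a suitable norm, $\log\|g\|_{\mathsf V_\sigma}=\chi_\sigma(a_\Delta(g))$. The cocycle $\beta=\beta_\vt$ and the Gromov product $\Gr:\F_\vt^{(2)}\to\fa_\vt$ are given, for $\sigma\in\vt$, by
$$\chi_\sigma\big(\beta(g,hp^+)\big)=\log\frac{\|ghe_\sigma\|}{\|he_\sigma\|},\qquad\chi_\sigma\big(\Gr(gp^-,hp^+)\big)=\log\frac{|e_\sigma^*(g^{-1}he_\sigma)|}{\|e^*_\sigma\circ g^{-1}\|\,\|he_\sigma\|}.$$
They satisfy $\Gr(gx,gy)-\Gr(x,y)=-\ii\beta(g,x)-\beta(g,y)$. So $\mu=e^{-\varphi(\Gr)}\bar\nu\otimes\nu$ is a $\Gamma$-invariant measure on $\F_\vt^{(2)}$, and $m=\mu\otimes\mathrm{Leb}$ is invariant under the action
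$$\g(x,y,v)=\big(\g x,\g y,v-\beta(\g,y)\big)$$
on $\F_\vt^{(2)}\times\fa_\vt$. In the coordinate $\bar v=v-\Gr(x,y)$ this action reads $\bar v\mapsto\bar v+\ii\beta(\g,x)$.

\subsection{Returns to a rank one box}
Let $\fn_0\subset\fn$ be the nilradicals of types $\vt_0$ and $\vt$. For $\ell\in\mathsf L$ put $\kappa(\ell)=\|\Ad\ell|_{\fn_0}\|$. Choose a continuous map $z\mapsto g_z\in\G$, defined near $p$, with $g_zp=z$ and $g_p=e$. When $z$ and $\g z$ are near $p$, define the cocycle
$$\ell(\g,z)=g_{\g z}^{-1}\,\g\,g_z\in\mathsf L.$$

\begin{lemma}\label{returns}
There are a compact neighborhood $B=B^-\times B^+$ of $p$ and a finite set $F\subset\Gamma$ with the following property. If $\g\notin F$ and $z,\g z\in B$, then $\ell=\ell(\g,z)$ satisfies $\kappa(\ell)\le1/2$ or $\kappa(\ell^{-1})\le1/2$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $\g_n$, and points $z_n$ with $z_n\to p$ and $\g_nz_n\to p$, such that $\ell_n=\ell(\g_n,z_n)$ has $\kappa(\ell_n^{\pm1})>1/2$. Write $\ell_n=k_n\exp(v_n)k_n'$, with $k_n,k_n'\in\mathsf K\cap\mathsf L$ and $v_n\to\infty$ in $\fa$. We extract subsequences freely.

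Fix $\sigma\in\vt\cap\Theta$. Let $\chi^+$ and $\chi^-$ be the highest and lowest weights of $\mathsf V_\sigma$, with weight lines $l^\pm$. Let $H^\pm$ be the sum of the weight spaces other than $l^\mp$. As $\vt=\ii\vt$, the group $\mathsf L$ preserves $l^\pm$ and $H^\pm$. In $\mathbb P(\mathsf V_\sigma)$, the rank one property of $\g_0$ says that $\Lambda_\sigma\cap H^\pm=\{l^\pm\}$.

Let $\Pi$ be the set of weights $\chi$ for which $\chi(v_n)$ stays at bounded distance from its maximum over all weights. Define $\Pi'$ in the same way with the minimum. These sets are disjoint, since $v_n\to\infty$. The image of $T=\lim\g_n/\|\g_n\|$ is an $\mathsf L$-translate of the sum of the weight spaces in $\Pi$. By Zariski-density it is spanned by points of $\Lambda_\sigma$. If $\chi^\mp\notin\Pi$, then $\im T\subset H^\pm$, so $\im T=l^\pm$ and $\Pi=\{\chi^\pm\}$. Using $\g_n^{-1}$, the same holds for $\Pi'$. By disjointness, $\Pi$ and $\Pi'$ are the two singletons $\{\chi^+\}$ and $\{\chi^-\}$.

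Suppose $\Pi=\{\chi^+\}$. If a positive root $\alpha$ involves $\sigma$, then the reflection of $\chi^+$ in $\alpha$ is a weight $\chi^+-t\alpha$ with $t>0$. So $\alpha(v_n)\to+\infty$. Using $\chi^-$, the same holds if $\alpha$ involves $\ii\sigma$. If instead $\Pi=\{\chi^-\}$, all these limits are $-\infty$. The highest root involves every simple root, so the sign does not depend on $\sigma$. Hence $\kappa(\ell_n)\to0$ or $\kappa(\ell_n^{-1})\to0$, a contradiction.
\end{proof}

We shrink $B$ so that $g_z^{-1}B^\pm$ is transverse to $p^\mp$ for all $z\in B$. For $z=(x,y)\in B$, put $\Gamma_z=\{\g:\g z\in B\}$. For $\g\in\Gamma_z$ one has $\beta(\g,y)=\beta(\ell(\g,z),p^+)+O(1)$.

\begin{cor}\label{count}
Uniformly in $z=(x,y)\in B$ and $t\ge0$,
$$\#\{\g\in\Gamma_z:\|\beta(\g,y)\|\le t\}\le C(1+t),\qquad\sum_{\g\in\Gamma_z}\min\big\{1,\kappa(\ell(\g,z)),\kappa(\ell(\g,z)^{-1})\big\}\le C.$$
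\end{cor}

\begin{proof}
Let $\g,\g'\in\Gamma_z$ with $\g'\g^{-1}\notin F$, and let $\ell,\ell'$ be the corresponding values of the cocycle. Lemma \ref{returns} applies to $\ell'\ell^{-1}$. So each of the quantities $\kappa(\ell)$, $\kappa(\ell^{-1})$ and $|\det\Ad\ell|_{\fn_0}|$ differs from the same quantity for $\ell'$ by a factor of at least $2$. Each of them therefore lies in a given interval $(2^j,2^{j+1}]$ for at most $\#F$ elements of $\Gamma_z$. The second estimate follows by summing geometric series. The first follows because $\log|\det\Ad\ell|_{\fn_0}|$ is a linear function of $\beta(\ell,p^+)$.
\end{proof}

\subsection{Functions with zero mean along leaves}
Fix smooth functions $b^\pm\ge0$, compactly supported in the interior of $B^\pm$ and positive at $p^\pm$. Normalize them so that $b^-\bar\nu$ and $b^+\nu$ are probabilities. Put $f_0(x,y)=e^{\varphi(\Gr(x,y))}b^-(x)b^+(y)$. For a real function $A$ on $B\times\fa_\vt$ with Gaussian decay in $v$, let $f=f_0A$, extended by zero, and define
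$$\|A\|_\Gamma^2=\sum_{\g\in\Gamma}\int f\cdot f\circ\g\;dm.$$
The sum converges absolutely by Corollary \ref{count}. Write $\bar f=\sum_\g f\circ\g$ and $\omega=\mathbf 1_Be^{-\|v\|^2}$. The function $\bar\omega$ is finite by the same corollary, and unfolding gives
$$\|A\|_\Gamma^2=\int_{B\times\fa_\vt}\bar f^{\,2}\,\frac{\omega}{\bar\omega}\,dm.$$
So $\|\cdot\|_\Gamma$ is a semi-norm, and $|A|\le A'$ implies $\|A\|_\Gamma\le\|A'\|_\Gamma$. By its definition it is invariant under translations in $v$.

Let $\mathsf E^-A$ be the average of $A$ over $x$ for the probability $b^-\bar\nu$, with $(y,v)$ fixed. Let $\mathsf E^+A$ be its average over $y$ for $b^+\nu$, with $(x,\bar v)$ fixed. Call $A$ \emph{null} if $\mathsf E^-A=0$ or $\mathsf E^+A=0$.

Decompose $v=v^\parallel+v^\perp$ along $V\oplus V^\perp$. For $1\le s\le T$ put
$$h_{s,T}(v)=s^{-d/2}\,T^{-(\dim V)/4}\exp\Big(-\frac{\|v^\perp\|^2}{4s}-\frac{\|v^\parallel\|^2}{4T}\Big).$$
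From now on constants do not depend on $s$ or $T$. One has
\begin{equation}\label{convolution}
\int h_{s,T}(v)h_{s,T}(v-w)\,dv=c\,s^{-d/2}\exp\Big(-\frac{\|w^\perp\|^2}{8s}-\frac{\|w^\parallel\|^2}{8T}\Big).
\end{equation}
Moreover, for $j\le3$ and $v'-v$ in a fixed bounded set,
\begin{equation}\label{derivatives}
\|\nabla^jh_{s,T}(v')\|\le C\,s^{-j/2}\,h_{2s,2T}(v).
\end{equation}

\begin{lemma}\label{null}
Let $A$ be null and of class $C^1$ on $B\times\fa_\vt$, with $|A|+\|\nabla A\|\le h_{2s,2T}(v)$. Then $\|A\|_\Gamma\le Cs^{-3/4}$.
\end{lemma}

\begin{proof}
Put $h=h_{4s,4T}$, which dominates bounded translates of $h_{2s,2T}$ up to a constant. Define
$$I(\g)=\int f\cdot f\circ\g\,dm,\qquad J(\g)=\int_{B\cap\g^{-1}B}\int h(v)\,h\big(v-\beta(\g,y)\big)\,dv\,d\mu(x,y).$$
Both are invariant under $\g\mapsto\g^{-1}$, and $|I(\g)|\le CJ(\g)$. We claim that for every $z\in B\cap\g^{-1}B$, with $\ell=\ell(\g,z)$,
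\begin{equation}\label{gain}
|I(\g)|\le C\,\eps(\ell)\,J(\g),\qquad\text{where }\eps(\ell)=\min\big\{1,\|\Ad\ell|_\fn\|,\|\Ad\ell^{-1}|_\fn\|\big\}.
\end{equation}

Suppose $\mathsf E^-A=0$. Replacing $\g$ by $\g^{-1}$ if necessary, we may assume that $\eps=\eps(\ell)$ equals $\|\Ad\ell|_\fn\|$ and is small. In the chart $\exp(\fn)p^-$ the element $\ell$ acts by $\Ad\ell$, so $\g B^-$ has diameter at most $C\eps$. If $\g B^-$ misses the support of $b^-$, then $I(\g)=0$. Otherwise $\g B^-\subset B^-$, and $B\cap\g^{-1}B=B^-\times(B^+\cap\g^{-1}B^+)$. For fixed $(y,v)$, the function $x\mapsto f(\g x,\g y,v-\beta(\g,y))$ has oscillation at most $C\eps\,h(v-\beta(\g,y))$ on $B^-$. We integrate it against $A\,b^-\bar\nu$, which has total mass zero. This gives \eqref{gain}.

If $\mathsf E^+A=0$, argue in the same way in the coordinates $(x,y,\bar v)$, with $B^+$ in place of $B^-$. The relevant contraction rate is now $\|\Ad\ell|_{\fn^-}\|=\|\Ad\ell^{-1}|_\fn\|$, where $\fn^-$ is the opposite nilradical.

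By \eqref{gain} and \eqref{convolution},
$$\|A\|_\Gamma^2\le Cs^{-d/2}\sup_{z=(x,y)\in B}\ \sum_{\g\in\Gamma_z}\eps\big(\ell(\g,z)\big)\,e^{-\|\beta(\g,y)^\perp\|^2/32s}.$$
In situation (I), $\fn=\fn_0$ and the sum is bounded by Corollary \ref{count}.

In situation (II), $\ell(\g,z)\in\mathsf M\exp(v)$ with $v=\beta(\g,y)+O(1)$. Since $V$ is a regular line, there is $c>0$ such that $\|v^\perp\|\le c\|v\|$ implies $\eps(\ell)\le e^{-c\|v\|}$. After decreasing $c$, every term of the sum is thus at most $C(e^{-c\|v\|}+e^{-c\|v\|^2/s})$. By Corollary \ref{count} the sum is at most $C\sqrt s$.

In both situations $\|A\|_\Gamma^2\le Cs^{-3/2}$.
\end{proof}

\subsection{Derivatives are almost sums of null functions}

\begin{lemma}\label{bracket}
Let $w\in\fa_\vt$. There is a constant $C$ with the following property. For a smooth $H:\fa_\vt\to\R$, let $M_j(v)$ be the supremum of $\|\nabla^jH\|$ on the ball of radius $C$ about $v$. Then on $B\times\fa_\vt$ one can write
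$$\partial_wH=A_1+\dots+A_k+R,$$
where $k\le C$, each $A_i$ is null with $|A_i|+\|\nabla A_i\|\le C(M_0+M_1+M_2)$, and $|R|\le CM_2$.
\end{lemma}

\begin{proof}
Let $u^-$ and $u^+$ be smooth functions with zero mean for $b^-\bar\nu$ and $b^+\nu$ respectively. Put
$$q(y)=\int u^-(x)\,\Gr(x,y)\,b^-(x)\,d\bar\nu(x),\qquad w=\int u^+(y)\,q(y)\,b^+(y)\,d\nu(y).$$
We first treat vectors $w$ of this form. The functions
$$A=u^-(x)\,u^+(y)\,H(\bar v),\qquad A'=dH_{\bar v}\big(u^+(y)q(y)-w\big)$$
are annihilated by $\mathsf E^+$, and $A-\mathsf E^-A$ is annihilated by $\mathsf E^-$. Since $\bar v=v-\Gr(x,y)$, Taylor's formula gives
$$\mathsf E^-A=-dH_v\big(u^+(y)q(y)\big)+O(M_2),\qquad A'=dH_v\big(u^+(y)q(y)\big)-\partial_wH+O(M_2).$$
Hence $\partial_wH=-A+(A-\mathsf E^-A)-A'+O(M_2)$, as required.

It remains to show that such vectors span $\fa_\vt$. Suppose a linear form $\psi$ annihilates all of them. Then $\psi\circ\Gr$ is the sum of a function of $x$ and a function of $y$ on the support of $b^-\bar\nu\otimes b^+\nu$. This support contains a neighborhood of $p$ in $\Lambda_\vt\times\Lambda_\vt$. By Lemma \ref{thick}, $\psi$ annihilates
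$$\Gr(x,y)-\Gr(x,p^+)-\Gr(p^-,y)+\Gr(p^-,p^+)$$
for all $(x,y)$ near $p$.

Fix $\sigma\in\vt$, and a homomorphism $\mathsf{SL}_2(\R)\to\G$ associated with $\sigma$. Let $n_t$ and $n_t^-$ be the images of the upper and lower unipotent matrices with entry $t$. For $(x,y)=(n_tp^-,n_t^-p^+)$ and $\sigma'\in\vt$, the value of $\chi_{\sigma'}$ on the above vector is
$$\log\big|e_{\sigma'}^*(n_t^{-1}n_t^-e_{\sigma'})\big|=\chi_{\sigma'}(\sigma^\vee)\log|1-t^2|.$$
For small $t\neq0$ this is non-zero exactly when $\sigma'=\sigma$. As $\sigma$ varies these vectors span $\fa_\vt$, so $\psi=0$.
\end{proof}

\subsection{The heat flow}

\begin{prop}\label{green}
There is $s_0\ge1$ such that
$$\sum_{\g\in\Gamma}\int f_0(x,y)\,f_0(\g x,\g y)\,e^{-\|\beta(\g,y)^\perp\|^2/8s_0}\,d\mu(x,y)<\infty.$$
\end{prop}

\begin{proof}
Fix $T$ and put $N(s)=\|h_{s,T}\|_\Gamma<\infty$. Convolution in $v$ with a probability measure does not increase $\|\cdot\|_\Gamma$. So $N$ is non-increasing, and $\|h_{2s,2T}\|_\Gamma\le CN(s)$. By \eqref{convolution} and Corollary \ref{count}, $N(T)^2\le CT^{(1-d)/2}\le C$.

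Let $(w_i)$ be an orthonormal basis of $V^\perp$. The heat equation reads $\partial_sh_{s,T}=\sum_i\partial_{w_i}H_i$, with $H_i=\partial_{w_i}h_{s,T}$. Apply Lemma \ref{bracket} to each $H_i$. By \eqref{derivatives}, the null terms and their gradients are bounded by $Cs^{-1/2}h_{2s,2T}$, and the remainders by $Cs^{-3/2}h_{2s,2T}$. Lemma \ref{null} gives
$$\|\partial_sh_{s,T}\|_\Gamma\le Cs^{-5/4}+Cs^{-3/2}N(s).$$
Integrating from $s_0$ to $T$, we obtain
$$N(s_0)\le N(T)+Cs_0^{-1/4}+Cs_0^{-1/2}N(s_0).$$
Choose $s_0$, independently of $T$, so that $Cs_0^{-1/2}\le1/2$. Then $N(s_0)$ is bounded uniformly in $T\ge s_0$. Expand $N(s_0)^2$ using \eqref{convolution} and let $T\to\infty$. Monotone convergence gives the result.
\end{proof}

\subsection{From the box to the whole group}
The following is a standard variant of a lemma of Abels-Margulis-Soifer \cite{AMS}.

\begin{lemma}\label{ams}
Let $U^\pm\subset B^\pm$ be neighborhoods of $p^\pm$. There is a finite set $S\subset\Gamma$ such that, for every $\g\in\Gamma$, some $\hat\g\in S\g S$ satisfies $\hat\g^{\pm1}U^\pm\subset U^\pm$ and
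$$\beta(\hat\g,y)=a_\vt(\g)+O(1)\ \text{ on }U^+,\qquad\beta(\hat\g^{-1},x)=\ii a_\vt(\g)+O(1)\ \text{ on }U^-.$$
\end{lemma}

\begin{proof}
Let $T_\sigma\in\operatorname{End}(\mathsf V_\sigma)$, $\sigma\in\Delta$, be non-zero. By irreducibility and Zariski-density, there are $g,g'\in\Gamma$ with $e_\sigma^*(gT_\sigma g'e_\sigma)\neq0$ for all $\sigma$. By compactness, for every $\g$ we can find $g,g'$ in a fixed finite set with
$$|e_\sigma^*(g\g g'e_\sigma)|\ge c\,\|\g\|_{\mathsf V_\sigma}\qquad\text{for all }\sigma\in\Delta.$$
It follows that $g\g g'\in n^-\mathsf M\exp(v)\,n$, where $v=a_\Delta(\g)+O(1)$, and $n^-\in\NN^-$ and $n\in\NN$ lie in fixed compact sets.

Put $\hat\g=\g_0^jg\g g'\g_0^j$, for a large $j$ independent of $\g$. This element has a decomposition of the same form, in which $n^-$ and $n$ are as close to the identity as we wish and $v$ is as deep in $\fa^+$ as we wish. The assertions follow, because $B^\pm$ is compact and transverse to $p^\mp$.
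\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $U^\pm$ so that $f_0\ge c$ on $U^-\times U^+$. For $\g\in\Gamma$, the set $\hat\g^{-1}U^-\times U^+$ and its image by $\hat\g$ both lie in $U^-\times U^+$. By Lemma \ref{ams}, its $\mu$-measure is at least
$$c\int_{U^-}e^{-\varphi(\ii\beta(\hat\g^{-1},x))}\,d\bar\nu(x)\ \ge\ c'\,e^{-\varphi(a_\vt(\g))}.$$
If $a_\vt(\g)\in\mathbb T_r(V)$, then $\|\beta(\hat\g,y)^\perp\|\le r+C$ on this set. The map $\g\mapsto\hat\g$ has fibers of bounded cardinality. Proposition \ref{green} therefore gives the convergence of the series.

In case (ii) we must still account for $\bar\nu$. Let $u\in V$ be a unit vector in the interior of $\fa^+$. Quint's growth indicator $\psi_\Gamma$ is homogeneous and $\ii$-invariant. Its value at $u$ is the infimum, over open cones $\mathcal C\ni u$, of the abscissa of convergence of $\sum_{a_\Delta(\g)\in\mathcal C}e^{-t\|a_\Delta(\g)\|}$. We use two results of Quint \cite[Th\'eor\`emes 8.1 and 8.4]{Q}. If $\F$ carries a $\varphi$-Patterson-Sullivan measure, then $\varphi\ge\psi_\Gamma$. Conversely, such a measure exists if $\varphi\ge\psi_\Gamma$ with equality at an interior point of $\fa^+$.

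Suppose that the series diverges for some $r$. On the tube one has $\varphi(a_\Delta(\g))=\varphi(u)\|a_\Delta(\g)\|+O(1)$, so $\psi_\Gamma(u)\ge\varphi(u)$. Hence $\varphi\circ\ii\ge\psi_\Gamma$, with equality at $\ii u$, and $\bar\nu$ exists. The first paragraph now gives a contradiction.

Finally, let $O_\g$ be the set of $y$ satisfying the second condition in \eqref{conical}. Then
$$1\ge\nu(\g^{-1}O_\g)=\int_{O_\g}e^{-\varphi(\beta(\g^{-1},y))}\,d\nu(y)\ge e^{-r\|\varphi\|}\,e^{\varphi(a_\vt(\g))}\,\nu(O_\g).$$
By the Borel-Cantelli lemma, applied for each integer $r$, the $V$-conical points have zero $\nu$-mass.
\end{proof}

\end{document}
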